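\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Ix}{I_{\X}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[The resolution of points on a projective variety]
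{On the minimal free resolution of a general set of points on a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{points, Minimal Resolution Conjecture, stable bundles, interpolation}
\subjclass[2020]{13D02, 14J60, 14N05}

\begin{abstract}
We study Musta\c{t}\u{a}'s Minimal Resolution Conjecture for large general sets of points on a smooth variety $Y \subseteq \pr^n$ of dimension at least two. Let $M$ be the restriction of $\Omega_{\pr^n}(1)$ to $Y$. We prove that the conjecture is true if $M$ is stable, apart from an explicit class of surfaces on which it fails, and that it is false if $M$ is not semistable. In particular, it holds on every smooth complete intersection of dimension at least three, on every Segre variety, and on all high Veronese re-embeddings of $Y$. The main step is to show that general points impose the expected number of conditions on the sections of every large twist of a stable vector bundle on $Y$.
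\end{abstract}

\maketitle

\section*{Introduction}

In this paper we determine the graded Betti numbers of a large general set of points $\X$ on a smooth projective variety $Y \subseteq \pr^n$, under a stability hypothesis on the embedding.

The Betti diagram of $\X$ is the diagram of $Y$ followed by two further rows. The Minimal Resolution Conjecture (MRC) predicts that these rows are as small as the Hilbert function allows. It was stated for $Y = \pr^n$ by Lorenzini \cite{Lo} and for arbitrary $Y$ by Musta\c{t}\u{a} \cite{Mu}. On $\pr^n$ it has counterexamples with few points \cite{EPSW}, but Hirschowitz and Simpson \cite{HS} proved it for $|\X| \gg 0$. The problem is thus to decide which varieties satisfy the MRC for all large sets of points.

Curves have received the most attention. The MRC holds on canonical curves \cite{FMP} and on general curves of degree at least $2n$ \cite{FL}, and it fails on curves of genus at least four embedded by a complete series of large degree \cite{FMP}. Surfaces have been treated one family at a time. These include quadrics \cite{GMR}, cubics \cite{Ca}, del Pezzo surfaces \cite{MP} and general quartics \cite{BMMN}; see also \cite{AFO}. In dimension three or more, we know of no variety other than projective space for which the MRC has been established for all large sets of points.

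Let $\dim Y \geq 2$ and $M = \Omega_{\pr^n}(1)|_Y$. Our main result (Theorem \ref{main}) says that the problem is governed by the slope stability of $M$. If $M$ is stable, then the MRC holds for all large sets of points, unless $Y$ belongs to an explicit class of surfaces parametrized by Pfaffians, where it fails. If $M$ is not semistable, then the MRC fails. Only the case of a strictly semistable $M$ is left undecided. The theorem gives the MRC whenever $\operatorname{Pic} Y$ is generated by the hyperplane class, for all Segre varieties, and, in contrast to the case of curves, for all high re-embeddings of any $Y$.

Related to this problem is Van Tuyl's treatment \cite{VT} of the generators of an ideal of points in multi-projective space. Its key idea is that a Hilbert function which stalls once remains constant, and that a non-zero divisor then confines the generators to a few degrees. In those degrees the count becomes the rank of a linear map, whose maximality is an open condition. In Section 2 we apply a similar reduction to all the syzygies of points on $Y$. As in \cite{FMP}, the maps that arise are evaluation maps for the bundles $\bigwedge^p M$.

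In Section 3 we use a stalling principle for the number of conditions imposed by each additional point on the sections of a vector bundle. If this number stalls, then the sections concentrate in a fixed subsheaf. Arguments of this type are due to {\AA}dlandsvik \cite{Ad} and to Taveira Blomenhofer and Casarotti \cite{BC} for secant varieties. They give maximal rank except in a short range of values of $|\X|$, and the difficulty lies in that range.

In Section 4 we remove the exceptional range, and prove that evaluation at general points has maximal rank for every large twist of a stable bundle (Theorem \ref{interpolation}). The analogous statement on curves is false \cite{Ra}. As in the m\'ethode d'Horace, we place some of the points on a curve, but we place too many there, so that they satisfy linear relations. The relations give a Petri map, as in Brill--Noether theory, and its kernel is itself a space of sections to which Section 3 applies.

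In Section 5 we show that the stability of $M$ passes to its exterior powers, outside the Pfaffian case. Here we use holonomy groups and symmetric powers in the manner of Balaji and Koll\'ar \cite{BK}. We then prove the main theorem and give examples.

\section{Preliminaries}

We work over $\C$, and set $R = \C[x_0,\ldots,x_n]$. Throughout, $Y \subseteq \pr^n$ is a smooth, irreducible, non-degenerate variety of dimension $d \geq 2$, with ideal $I_Y$, hyperplane class $H$ and Hilbert polynomial $P$. The bundle $M$, of rank $n$, is defined by
\[
0 \longrightarrow M \longrightarrow R_1 \otimes \Oo_Y \longrightarrow \Oo_Y(1) \longrightarrow 0.
\]

The \emph{slope} of a torsion-free sheaf $F \neq 0$ is $\mu(F) = c_1(F)H^{d-1}/\rk F$. A torsion-free sheaf $E$ is \emph{stable} (resp.\ \emph{semistable}) if $\mu(F) < \mu(E)$ (resp.\ $\leq$) for all subsheaves $F$ with $0 < \rk F < \rk E$. A subsheaf $F \subseteq E$ is \emph{saturated} if $E/F$ is torsion-free. Our reference for these notions is \cite{HL}.

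\begin{lemma}\label{constant}
Let $E$ be a stable vector bundle and $\Lambda$ a finite-dimensional vector space. If $F \subseteq E \otimes \Lambda$ is saturated, then either $F = E \otimes \Lambda'$ for a subspace $\Lambda' \subseteq \Lambda$, or $\mu(F) < \mu(E)$.
\end{lemma}

\begin{proof}
Since $E \otimes \Lambda$ is semistable, we may assume that $F \neq 0$ and $\mu(F) = \mu(E)$. Then $F$ contains a saturated stable subsheaf $F_1$ of the same slope, and $F_1$ is reflexive. A non-zero projection $F_1 \to E$ is an isomorphism outside codimension two, and hence an isomorphism. As $\operatorname{End} E = \C$, we get $F_1 = E \otimes \C v$ for some $v \in \Lambda$. Now apply induction to $F/F_1 \subseteq E \otimes (\Lambda/\C v)$.
\end{proof}

We shall need the following three known results.

\begin{theorem}[Mehta--Ramanathan, see {\cite[Theorem 7.2.1]{HL}}]\label{restriction}
If $E$ is a semistable vector bundle on $Y$, then there are positive integers $e_1,\ldots,e_{d-1}$ such that $E$ is semistable on the curve cut out by general divisors $D_i \in |e_iH|$.
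\end{theorem}

\begin{theorem}[\cite{UY,Ko}; see also \cite{BK}]\label{holonomy}
A stable vector bundle $E$ has a Hermite--Einstein metric. Let $G \subseteq GL(E_y)$ be the Zariski closure of its holonomy group at $y \in Y$; this group is reductive. If $E'$ is a symmetric or exterior power of $E$ or $E^*$, then $G$-submodules of $E'_y$ define holomorphic direct summands of $E'$, and $\operatorname{End} E' = \operatorname{End}_G E'_y$. Such a summand is stable if and only if the submodule is irreducible.
\end{theorem}

\begin{theorem}[\cite{On}]\label{transitive}
If a connected reductive subgroup of $GL_n$, $n \geq 2$, acts transitively on $\pr^{n-1}$, then its derived group is $SL_n$ or a conjugate of $Sp_n$.
\end{theorem}

\section{On the Betti numbers of a set of points}

Let $\X$ be a general set of $s \gg 0$ points of $Y$. Its Hilbert function is $H_{\X}(t) = \min\{\dim (R/I_Y)_t, s\}$. Let $m$ be the large integer determined by
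\begin{equation}\label{range}
P(m-1) \leq s < P(m),
\end{equation}
and write $\beta_{i,j} = \dim \Tor_i^R(R/\Ix,\C)_j$. For $0 \leq p \leq n$ consider the evaluation map
\[
\ev_p : H^0\big(\textstyle\bigwedge^p M(m)\big) \longrightarrow \bigwedge^p M(m)|_{\X}.
\]
The next result is known \cite{Mu,FMP}. We include a proof, whose first part is the non-zero divisor argument of \cite[Theorems 2.1 and 3.6]{VT}.

\begin{theorem}\label{betti}
The numbers $\beta_{i,i+j}$ agree with those of $R/I_Y$ for $j \leq m-2$, and vanish for $j \geq m+1$. The two remaining rows are given by
\[
\beta_{p+1,p+m} = \dim \ker \ev_p, \qquad \beta_{p,p+m} = \dim \coker \ev_p.
\]
\end{theorem}

\begin{proof}
The ideals $\Ix$ and $I_Y$ agree in degrees less than $m$, which gives the first claim. Let $L$ be a linear non-zero divisor on $R/\Ix$. Since $H_{\X}(t) = s$ for $t \geq m$, the ring $R/(\Ix,L)$ vanishes in degrees greater than $m$. Its Betti numbers over $R/(L)$ are the $\beta_{i,j}$, so the second claim follows.

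Set $J = \Ix/I_Y$. As $m$ is large, $\Tor_i(R/I_Y,\C)_{p+m} = 0$ for $i \leq p+1$. Hence $\beta_{p+1,p+m}$ and $\beta_{p,p+m}$ are the dimensions of $\Tor_p(J,\C)_{p+m}$ and $\Tor_{p-1}(J,\C)_{p+m}$. If $\I$ is the ideal sheaf of $\X$ in $Y$, then $J_t = H^0(\I(t))$ for $t \geq m-1$, while $J_{m-1} = 0$ and $H^1(\I(m)) = 0$. Tensor the sequences
\begin{equation}\label{koszul}
0 \longrightarrow \textstyle\bigwedge^p M \longrightarrow \bigwedge^p R_1 \otimes \Oo_Y \longrightarrow \bigwedge^{p-1} M(1) \longrightarrow 0
\end{equation}
with twists of $\I$. They show that $H^0(\bigwedge^p M \otimes \I(t))$ is the space of Koszul cycles in $\bigwedge^p R_1 \otimes J_t$, and that the two Tor spaces are $H^0$ and $H^1$ of $\bigwedge^p M \otimes \I(m)$. Since $H^1(\bigwedge^p M(m)) = 0$, these are the kernel and cokernel of $\ev_p$.
\end{proof}

By \eqref{koszul}, the difference $\beta_{p+1,p+m} - \beta_{p,p+m}$ equals
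\[
v_p(s) := \sum_{i=0}^{p} (-1)^i \binom{n+1}{p-i} P(m+i) - s\binom{n}{p}.
\]

\begin{definition}
The \emph{MRC holds for $s$ points on $Y$} if, for all $p$,
\[
\beta_{p+1,p+m} = \max\{v_p(s),0\} \quad\text{and}\quad \beta_{p,p+m} = \max\{-v_p(s),0\}.
\]
Equivalently, every $\ev_p$ has maximal rank.
\end{definition}

\section{Points in generic position for a vector bundle}

Let $E$ be a vector bundle of rank $r$ on $Y$, and let $W \subseteq H^0(E)$ be a subspace of dimension $w$. For a finite set $T \subseteq Y$, let $W(-T)$ be the space of sections in $W$ that vanish on $T$. For a subsheaf $F \subseteq E$, set $W_F = W \cap H^0(F)$.

Let $h(j)$ be the codimension of $W(-T)$ in $W$ for a general set $T$ of $j$ points, and set $a_j = h(j+1) - h(j)$. Then $a_j$ is the rank of the subsheaf generated by $W(-T)$. So $r \geq a_0 \geq a_1 \geq \cdots$, and $a_j = 0$ if and only if $h(j) = w$. We say that $W$ has \emph{maximal rank} if $h(j) = \min\{w,jr\}$ for all $j$.

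We first examine what happens when the sequence $a_j$ stalls.

\begin{lemma}\label{stall}
If $a_j = a_{j+1} = a > 0$, then there is a saturated subsheaf $F \subseteq E$ of rank $a$ with $\dim W_F = w - h(j) + ja$.
\end{lemma}

\begin{proof}
Let $F_T$ be the saturation of the subsheaf generated by $W(-T)$. If $S$ is a general set of $j+1$ points and $y \in S$, then $F_S \subseteq F_{S \setminus \{y\}}$. Both sheaves are saturated of rank $a$, so they are equal. Thus, for a general set $T$ of $j$ points, $F_T$ is unchanged when one point of $T$ is replaced by a general point. Replacing the points one at a time, we see that $F_T = F$ is independent of the general set $T$.

It follows that $W(-T) = W_F(-T)$. The increments of the space $W_F$ are non-increasing and at most $a$, and the one with index $j$ equals $a$. Therefore $T$ imposes exactly $ja$ conditions on $W_F$, as required.
\end{proof}

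\begin{theorem}\label{approx}
With the notation as above:
\begin{enumerate}
\item[$(i)$] Suppose $\dim W_F < \frac{\rk F}{r}\,w$ for all saturated $F$ with $0 < \rk F < r$. Then $h(j) = jr$ whenever $jr \leq w - r^2$.
\item[$(ii)$] Suppose $\tau \geq 0$ and $\dim W_F \leq \tau \rk F$ for all saturated $F$, including $F = E$. Then $h(j) = w$ whenever $j \geq \tau + r$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(i)$ Assume that $a_j = a_{j+1} = a$ with $0 < a < r$, and take $F$ as in Lemma \ref{stall}. Then $\dim W_F \geq w - j(r-a)$ and $\dim W_F \geq ja$. Averaging these bounds with weights $a/r$ and $1-a/r$ gives $\dim W_F \geq aw/r$, a contradiction. So each of the values $1,\ldots,r-1$ occurs at most once among the $a_j$. If $r$ occurs $j_0$ times, then $w \leq j_0r + \binom{r}{2}$. Hence $jr \leq w - r^2$ implies $j \leq j_0$.

$(ii)$ If $a_j = a_{j+1} = a > 0$, then $w - h(j) \geq 2a$. Lemma \ref{stall} gives $(j+2)a \leq \tau a$. So from the index $\lfloor \tau \rfloor$ onwards, the sequence $a_j$ decreases strictly until it reaches zero. Thus $a_j = 0$ for $j \geq \lfloor \tau \rfloor + r$.
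\end{proof}

To reach the values of $j$ near $w/r$ we use the usual first order criterion for determinantal loci. Let $\X$ be any set of $s$ distinct points. Let $K = W(-\X)$, and let $\Lambda$ be the space of \emph{relations} on $\X$, that is, of tuples $\lambda = (\lambda_y) \in \bigoplus_{y \in \X} E_y^*$ with $\sum_y \lambda_y(u(y)) = 0$ for all $u \in W$. A section $u$ that vanishes at $y$ has a well-defined derivative $du(y) \in E_y \otimes T_y^*Y$. This gives the \emph{Petri map}
\[
\Phi : K \otimes \Lambda \longrightarrow \bigoplus_{y \in \X} T_y^*Y, \qquad u \otimes \lambda \longmapsto \big(\lambda_y(du(y))\big)_{y \in \X}.
\]

\begin{lemma}\label{petri}
If $\Phi$ is injective for some set $\X$ of $s$ points, then $h(s) = \min\{w,sr\}$.
\end{lemma}

\begin{proof}
On a neighbourhood $U$ of $\X$ in $Y^s$, write the evaluation map as a block matrix $\left(\begin{smallmatrix} \alpha & \beta \\ \gamma & \delta \end{smallmatrix}\right)$, where $\alpha$ is invertible and $\beta,\gamma,\delta$ vanish at $\X$. Its rank is $\rk \alpha + \rk \psi$, where $\psi = \delta - \gamma\alpha^{-1}\beta$. The differential at $\X$ of the morphism $\psi : U \to \operatorname{Hom}(K,\Lambda^*)$ is that of $\delta$, which is the transpose of $\Phi$. It is surjective, so $\psi$ is dominant. Hence $\psi$ has maximal rank at a general point of $U$.
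\end{proof}

\section{On the sections of a stable bundle}

To apply Theorem \ref{approx} we need to know that subsheaves of a stable bundle have fewer than their share of sections, by a margin that grows with the twist. Estimates of this kind are standard (cf.\ \cite[Sections 3.3 and 4.4]{HL}). We prove the version we need.

\begin{proposition}\label{margin}
Let $E$ be a stable vector bundle of rank $r$, and let $q \geq 1$. There are $\varepsilon > 0$ and $m_0$ such that
\[
h^0(F(m)) \leq \frac{\rk F}{r}\,h^0(E(m)) - \varepsilon m^{d-1}
\]
for all $m \geq m_0$ and all saturated $F \subseteq E \otimes \C^q$ not of the form $E \otimes \Lambda'$.
\end{proposition}

\begin{proof}
Take $e_1,\ldots,e_{d-1}$ as in Theorem \ref{restriction}. Let $B$ be a general curve of this type, let $g$ be its genus, and set $\chi(t) = \chi(E(t)|_B)$. Fix $t_0$ with $\chi(t_0) \geq r(g+1)$. These data do not depend on the choice of $B$. All implied constants below are independent of $F$.

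\noindent\emph{Step 1.} Let $t \geq t_0$ and $\sigma = \chi(t)/r$. We claim that every subsheaf $F'$ of $E(t)|_B \otimes \C^q$ satisfies $h^0(F') \leq \sigma \rk F'$, and that $h^0(F') \leq \sigma \rk F' - 1/r$ if $F'$ has smaller slope than $E(t)|_B$.

If $H^1(F') = 0$, then $h^0(F') = \chi(F')$, and both claims follow from semistability and the fact that $r\sigma$ is an integer. Otherwise there is a non-zero map $F' \to \omega_B$. Applying induction on the rank to its kernel gives
\[
h^0(F') \leq \sigma(\rk F' - 1) + g \leq \sigma \rk F' - 1.
\]

\noindent\emph{Step 2.} Given $F$, choose the divisors $D_i$ general with respect to $F$. Then $F$ restricts to a subsheaf of $E \otimes \C^q$ on each $D_1 \cap \cdots \cap D_i$, and to a subbundle on $B$. Let $N(t)$ be the number of $(j_i) \in \N^{d-1}$ with $\sum j_ie_i = t$. The restriction sequences give
\[
h^0(F(m)) \leq \sum_{t \leq m} N(m-t)\,h^0(F(t)|_B).
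\]
We have $N(t) = O(t^{d-2})$, while $\sum_{t \leq m} N(t)$ is asymptotic to a positive multiple of $m^{d-1}$. For $t < t_0$ the number $h^0(F(t)|_B)$ is at most $q\chi(t_0)$, and it is zero once $E(t)|_B$ has negative slope. So these terms contribute $O(m^{d-2})$. By Lemma \ref{constant} we have $\mu(F) < \mu(E)$, and the same holds on $B$. Step 1 therefore yields
\begin{equation}\label{upper}
h^0(F(m)) \leq \sum_{t_0 \leq t \leq m} N(m-t)\Big(\frac{\rk F}{r}\chi(t) - \frac{1}{r}\Big) + O(m^{d-2}).
\end{equation}

On the other hand, apply the difference operators $f(t) \mapsto f(t) - f(t-e_i)$, for $i = 1,\ldots,d-1$, to the function $h^0(E(t))$. The result is zero for $t \ll 0$ and equals $\chi(t)$ for $t \gg 0$. Summing back gives
\[
h^0(E(m)) = \sum_{t_0 \leq t \leq m} N(m-t)\chi(t) + O(m^{d-2}).
\]
Comparing this with \eqref{upper} proves the proposition.
\end{proof}

\begin{theorem}\label{interpolation}
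Let $E$ be a stable vector bundle on a smooth projective variety $Y$ of dimension at least two. Then $H^0(E(m))$ has maximal rank for all $m \gg 0$.
\end{theorem}

\begin{proof}
Let $r = \rk E$, $W = H^0(E(m))$ and $w = \dim W$. It is enough to show that $h(s) = \min\{w,sr\}$ when $s$ is $\lfloor w/r \rfloor$ or $\lceil w/r \rceil$. So assume $|w - sr| < r$. We shall construct a set of $s$ points whose Petri map is injective.

\noindent\emph{Step 1. The points on a curve.} Fix a smooth irreducible curve $C \subseteq Y$. Choose $z_0$ so large that $H^0(E|_C \otimes L) = 0$ for every line bundle $L$ of degree $-z_0$ on $C$, and so that
\[
q := rz_0 - \chi(E|_C) \geq r^2 + r.
\]
Set $c = rq(rq+q+r)$. None of these numbers depends on $m$.

Let $Z$ be any set of $z = m\deg C + z_0$ distinct points of $C$. For $m \gg 0$ the restriction $W \to H^0(E(m)|_C)$ is surjective, and its target has dimension $rz - q$. By the choice of $z_0$, a section that vanishes on $Z$ vanishes on $C$. Hence
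\[
W' := W(-Z) = H^0(E \otimes \I_C(m)), \qquad w' := \dim W' = w - rz + q,
\]
and the space $\Lambda$ of relations on $Z$ has dimension $q$.

We claim that for $m \gg 0$,
\begin{equation}\label{slack}
\dim\,(W' \otimes \Lambda)_F \leq \frac{\rk F}{r}\,w' - c
\end{equation}
for every saturated $F \subseteq E(m) \otimes \Lambda$ not of the form $E(m) \otimes \Lambda'$. If $d \geq 3$, this follows from Proposition \ref{margin}, because $w - w' = O(m)$. If $d = 2$, then $W'$ is the space of all sections of $E(-C)(m)$, and we apply Proposition \ref{margin} to the stable bundle $E(-C)$.

\noindent\emph{Step 2. The remaining points.} Set $j = s - z$. Since $d \geq 2$, the number $j$ tends to infinity with $m$. The integer $\kappa := w' - jr = w - sr + q$ satisfies $r^2 < \kappa < q + r$.

Let $T$ be a general set of $j$ points of $Y$, and set $\X = Z \cup T$. Applied to the subsheaves of a single copy of $E(m)$, the bound \eqref{slack} shows that $W'$ satisfies the hypothesis of Theorem \ref{approx} $(i)$. So $T$ imposes $jr$ independent conditions on $W'$. The part on $T$ of any relation on $\X$ annihilates $W'$, and is therefore zero. Thus the space of relations on $\X$ is $\Lambda$, and $K = W(-\X) = W'(-T)$.

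It follows that the Petri map of $\X$ is the restriction to $K \otimes \Lambda$ of
\[
\Phi' : W' \otimes \Lambda \longrightarrow \bigoplus_{y \in Z} T_y^*Y, \qquad u \otimes \lambda \longmapsto \big(\lambda_y(du(y))\big)_{y \in Z}.
\]
The map $\Phi'$ does not depend on $T$. We regard $\Nn = \ker \Phi'$ as a space of sections of the bundle $E(m) \otimes \Lambda$, which has rank $rq$. The kernel of the Petri map of $\X$ is then $\Nn(-T)$.

\noindent\emph{Step 3. For $m \gg 0$ and $0 \neq \lambda \in \Lambda$, the map $\Phi'$ has rank at least $c$ on $W' \otimes \lambda$.} Choose $m_1$ so that $E(m_1)$ and $E \otimes \I_C(m_1)$ are globally generated, and let $m \geq m_1 + c$. Any $c$ distinct points are separated by forms of degree $m - m_1$, so they carry no non-zero relation. Hence there are $c$ points $y_1,\ldots,y_c \in Z$ at which $\lambda$ is non-zero.

The derivatives at $y_i$ of the sections of $E \otimes \I_C(m_1)$ fill out the tensor product of the fibre of $E(m_1)$ with the conormal space of $C$. This conormal space is non-zero because $d \geq 2$. Multiply a suitable section by a form of degree $m - m_1$ that vanishes at the other $y_l$ but not at $y_i$. We obtain $u_i \in W'$ with $\lambda_{y_i}(du_i(y_i)) \neq 0$ and $du_i(y_l) = 0$ for $l \neq i$. The $c$ vectors $\Phi'(u_i \otimes \lambda)$ are linearly independent.

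\noindent\emph{Step 4. We have $\Nn(-T) = 0$.} Let $F \subseteq E(m) \otimes \Lambda$ be a non-zero saturated subsheaf. Then
\[
\dim \Nn_F \leq \frac{\rk F}{r}\,w' - c.
\]
Indeed, if $F = E(m) \otimes \Lambda'$, then $\Nn_F$ is the kernel of $\Phi'$ on $W' \otimes \Lambda'$, and we use Step 3. Otherwise we use \eqref{slack}.

Put $\tau = j - rq$, which is positive for $m \gg 0$. We have $w'/r = \tau + rq + \kappa/r$, and $c \geq (rq + \kappa/r)\rk F$ because $\rk F \leq rq$. Hence $\dim \Nn_F \leq \tau \rk F$. Since $j = \tau + rq$, Theorem \ref{approx} $(ii)$ gives $\Nn(-T) = 0$.

The Petri map of $\X$ is thus injective, and Lemma \ref{petri} completes the proof.
\end{proof}

\begin{remark}
The theorem of Hirschowitz and Simpson \cite{HS} is the case in which $Y = \pr^n$ and $E = \Omega^p_{\pr^n}$. For $d = 1$ the theorem is false, since there are stable bundles of integral slope on curves that have no theta divisor; such examples originate with Raynaud \cite{Ra}.
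\end{remark}

\section{On the expected Betti numbers}

In view of Theorems \ref{betti} and \ref{interpolation}, we must decide when the bundles $\bigwedge^p M$ are stable. Exterior powers of a stable bundle can decompose, so we need a special property of $M$. We find it in the symmetric powers of $Q = M^*$.

\begin{lemma}\label{simple}
For all $k \geq 1$ we have $\operatorname{End}(S^kQ) = \C$.
\end{lemma}

\begin{proof}
Let $V = R_1^*$, so that the points of $Y$ are lines in $V$. There is an exact sequence
\[
0 \longrightarrow S^{k-1}V \otimes \Oo_Y(-1) \longrightarrow S^kV \otimes \Oo_Y \longrightarrow S^kQ \longrightarrow 0.
\]
Since $d \geq 2$, Kodaira vanishing gives $H^0(\Oo_Y(-1)) = H^1(\Oo_Y(-1)) = 0$. So $S^kQ$ is generated by $H^0(S^kQ) = S^kV$.

An endomorphism of $S^kQ$ therefore comes from an endomorphism $\varphi$ of $S^kV$ that preserves $y \cdot S^{k-1}V$ for every $y \in Y$. For distinct points $y_1,\ldots,y_k$, the intersection of these subspaces is spanned by the product $y_1 \cdots y_k$, which is thus an eigenvector of $\varphi$. As $Y^k$ is irreducible, all such products lie in one eigenspace. They span $S^kV$ because $Y$ is non-degenerate. Hence $\varphi$ is a scalar.
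\end{proof}

\begin{definition}
We call $Y$ \emph{Pfaffian} if $n \geq 4$ and there is an everywhere non-degenerate alternating form $\bigwedge^2 M \to A^{-1}$ for some line bundle $A$.
\end{definition}

In this case $n$ is even, and the Pfaffian of the form gives $\Oo_Y(1) \cong A^{n/2}$. The composite $V \otimes \Oo_Y \to Q \cong M \otimes A \to R_1 \otimes A$ is an alternating matrix of size $n+1$ and constant rank $n$. Its submaximal Pfaffians are the coordinates on $Y$, which explains the name. The form also gives a splitting $\bigwedge^2 M = A^{-1} \oplus M_2$.

\begin{lemma}\label{pfaffian}
If $Y$ is Pfaffian, then $d = 2$, and for all $m$,
\[
\chi(M_2(m)) = \rk M_2 \cdot \Big(\chi(A^{-1}(m)) - \frac{nA^2}{4}\Big).
\]
\end{lemma}

\begin{proof}
We compute in rational cohomology, where $H = nA/2$. The class
\[
\xi = \ch(M)e^{A/2} = (n+1)e^{A/2} - e^{(n+1)A/2}
\]
has no terms of odd degree, because $M^* \cong M \otimes A$. Its term of degree three is a non-zero multiple of $A^3$. As $A$ is ample, this forces $d = 2$.

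Now $\xi = n + \xi_2$ with $\xi_2 = -n(n+1)A^2/8$. Hence $\ch(\bigwedge^2 M)e^A = \binom{n}{2} + (n-2)\xi_2$. Since $\rk M_2 = (n-2)(n+1)/2$, we get $\ch(M_2)e^A = \rk M_2 \cdot (1 - nA^2/4)$. The formula follows from Riemann--Roch.
\end{proof}

\begin{proposition}\label{wedge}
Suppose that $M$ is stable. If $Y$ is not Pfaffian, then $\bigwedge^p M$ is stable for all $0 \leq p \leq n$. If $Y$ is Pfaffian, then $M_2$ is stable.
\end{proposition}

\begin{proof}
Let $G \subseteq GL(M_y)$ be the group of Theorem \ref{holonomy}. By Lemma \ref{simple}, it acts irreducibly on each space $S^kQ_y$ of forms of degree $k$ on $M_y$. The ideal of a closed orbit in the projective space of lines of $M_y$ is $G$-invariant, so it is zero. Thus $G$ acts transitively on this projective space, and so does its identity component. By Theorem \ref{transitive}, the derived group $G'$ of the identity component is $SL_n$, or else $n \geq 4$ and $G' = Sp_n$.

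If $G' = SL_n$, then each $\bigwedge^p M_y$ is irreducible, so each $\bigwedge^p M$ is stable. In particular $Y$ is not Pfaffian. If $G' = Sp_n$, then $G$ normalizes $G'$, so it preserves the symplectic form up to scalars. The line spanned by this form defines a line subbundle $A \subseteq \bigwedge^2 Q$ of non-degenerate forms, and $Y$ is Pfaffian. The module $\bigwedge^2 M_y$ is the sum of a line and an irreducible module, so $M_2$ is stable.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $Y \subseteq \pr^n$ be a smooth, irreducible, non-degenerate variety of dimension $d \geq 2$.
\begin{enumerate}
\item[$(i)$] If $M$ is stable, and $Y$ is not a Pfaffian surface with $nA^2 > 4$, then the MRC holds for $s$ points on $Y$ for all $s \gg 0$.
\item[$(ii)$] If $M$ is not semistable, or if $Y$ is a Pfaffian surface with $nA^2 > 4$, then the MRC fails for infinitely many $s$.
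\end{enumerate}
In particular, if $d \geq 3$ and $M$ is stable, then the MRC holds for all $s \gg 0$.
\end{theorem}

\begin{proof}
$(i)$ The integer $m$ of \eqref{range} tends to infinity with $s$. If $Y$ is not Pfaffian, then Proposition \ref{wedge} and Theorem \ref{interpolation} show that every $\ev_p$ has maximal rank for $s \gg 0$.

Otherwise $n = 4$ and $A^2 = 1$. The bundle $\bigwedge^3 M \cong Q(-1)$ is stable, so only $\ev_2$ needs attention. Let $m \gg 0$ and $t = h^0(A^{-1}(m))$. By Lemma \ref{pfaffian} we have $h^0(M_2(m)) = 5(t-1)$, and $\rk M_2 = 5$. Theorem \ref{interpolation} applies to both summands of $\bigwedge^2 M$. On each of them, evaluation is surjective for $s \leq t-1$ and injective for $s \geq t$. So $\ev_2$ has maximal rank.

$(ii)$ For $m \gg 0$ and $1 \leq p < n$, Riemann--Roch gives
\[
\frac{\chi(\bigwedge^p M(m))}{\binom{n}{p}} = P(m) - \frac{p}{n}\big(P(m) - P(m-1)\big) + O(m^{d-2}).
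\]
Hence an integer $s$ within a bounded distance of this number satisfies \eqref{range}.

Suppose that $F \subseteq M$ has $\mu(F) > \mu(M)$, and take $s = \lceil h^0(M(m))/n \rceil$. Since $d \geq 2$, we have $h^0(F(m)) > s \rk F$ for $m \gg 0$. So $\ev_1$ is not injective, although its source is no larger than its target.

Suppose that $Y$ is Pfaffian with $nA^2 > 4$, and take $s = h^0(A^{-1}(m)) - 1$. Then $\ev_2$ has a kernel on the summand $A^{-1}$. By Lemma \ref{pfaffian} we have $h^0(M_2(m)) < s \rk M_2$, so it has a cokernel on the summand $M_2$.
\end{proof}

\begin{corollary}\label{examples}
The MRC holds for all $s \gg 0$ on each of the following varieties of dimension at least two.
\begin{enumerate}
\item[$(i)$] A smooth variety whose Picard group is generated by $\Oo_Y(1)$. This includes smooth complete intersections of dimension at least three, and Grassmannians in the Pl\"ucker embedding.
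\item[$(ii)$] A Segre variety $\pr^{n_1} \times \cdots \times \pr^{n_k}$.
\item[$(iii)$] Any smooth projective variety embedded by the complete series $|L^e|$, where $L$ is very ample and $e \gg 0$.
\end{enumerate}
\end{corollary}

\begin{proof}
In $(i)$ and $(ii)$ the class $H$ is not divisible, so $Y$ is not Pfaffian. In $(iii)$, a Pfaffian surface would have $n/2 \leq (n/2)A \cdot L = eL^2$, whereas $n$ grows like $e^2$. It remains to check that $M$ is stable. In case $(iii)$ this is a theorem of Ein, Lazarsfeld and Mustopa \cite{ELM} for surfaces, and of Rekuski \cite{Re} in all dimensions.

For the other cases, let $D = \deg Y$, so that $\mu(M) = -D/n$. Let $F \subseteq M$ be saturated of rank $a$, with $0 < a < n$. Then $F$ is given by a rational map from $Y$ to a Grassmannian of subspaces of $R_1$, whose Pl\"ucker coordinates are sections of $(\det F)^{-1}$. This map is not constant, since no linear form vanishes on $Y$. In case $(i)$ it follows that $\det F = \Oo_Y(-c)$ with $c \geq 1$, whence $\mu(F) \leq -D/a < \mu(M)$.

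In case $(ii)$ we use induction on $k$. We have $\det F = \Oo(-c_1,\ldots,-c_k)$, where the $c_i$ are non-negative and not all zero. If all are positive, we conclude as before. Otherwise write $Y = Y' \times Y''$, where $Y'$ is the product of the factors with $c_i > 0$. Let $d',d''$ be the dimensions of these two Segre varieties, and $n',n''$ those of their spans. The rational map factors through $Y'$, so $F$ is pulled back from a subsheaf of a direct sum of copies of the stable bundle $M_{Y'}$. The hyperplane class of $\pr^{n_i}$ has degree $Dn_i/d$ on $Y$. Therefore $\mu(F) \leq -Dd'/(dn')$. Since $n = n' + n'' + n'n''$ and $n'' \geq d''$, we have $d'n > n'(d'+d'') = n'd$. Hence $\mu(F) < \mu(M)$.
\end{proof}

The first alternative of Theorem \ref{main} $(ii)$ occurs in every dimension.

\begin{example}
Let $Y = \pr^1 \times \pr^{d-1}$ and $a \geq 4$. Choose $2d+2$ sections of $\Oo(a,1)$ that embed $Y$. Add to them $u_0g$ and $u_1g$, where $u_0,u_1$ is a basis of $H^0(\Oo(1,0))$ and $g$ is a non-zero section of $\Oo(a-1,1)$. The span of these sections embeds $Y$ in $\pr^n$ with $n \leq 2d+3$ and degree $da > n$. The syzygy $u_1(u_0g) - u_0(u_1g) = 0$ gives a subsheaf $\Oo(-1,0) \subseteq M$ of slope $-1 > -da/n$. So the MRC fails on $Y$ for infinitely many $s$.
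\end{example}

Theorem \ref{main} does not cover the case in which $M$ is semistable but not stable, and we have not made the bound on $s$ explicit. We end with the questions that this leaves.

\begin{question}
Which varieties with strictly semistable $M$ satisfy the MRC for all $s \gg 0$? When $M$ is not semistable, can the Betti numbers of a large general set of points be read from the Harder--Narasimhan filtrations of the bundles $\bigwedge^p M$? When $M$ is stable, how large must $s$ be in Theorem \ref{main}?
\end{question}

\end{document}
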